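# Measure equivalence rigidity of hyperbolic groups with vanishing first $\ell^2$-Betti number

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\Gamma$ be a non-elementary word hyperbolic group whose first $\ell^2$-Betti number vanishes and which does not split over a virtually cyclic subgroup. We prove that there is a single locally compact group whose lattices are, up to finite kernels, exactly the countable groups Measure Equivalent to $\Gamma$. No integrability of the coupling is assumed. In particular, every hyperbolic group which is Measure Equivalent to $\Gamma$ is quasi-isometric to $\Gamma$.

## 1. Introduction and statement of main results

*Definition* 1.1 ([Gr]). A *coupling* of countable groups $\Gamma$ and $\Lambda$ is a nonzero $\sigma$-finite Lebesgue space $(\Omega,m)$ with commuting free measure-preserving actions of $\Gamma$ and $\Lambda$, each having a fundamental domain of finite measure. The groups are *Measure Equivalent* (ME) if they have a coupling.

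Two lattices in one locally compact group are ME. Furman [Fu] proved a converse in higher rank: the ME class of a lattice in a simple Lie group of real rank at least two consists, up to finite groups, of the lattices in that Lie group. He asked what happens in rank one, and how ME is related to quasi-isometry. Rigidity was later established for mapping class groups [Ki] and for $\mathrm{Out}(F_N)$ [GH].

For hyperbolic groups, the published rigidity theorems that we know of assume that the coupling is *integrable*. The closest is that of Bader, Furman and Sauer [BFS1] on lattices in $\mathrm{Isom}(\mathbb H^n)$, $n\ge3$. Some hyperbolic groups are not rigid at all. Free groups and surface groups form part of one very large ME class, and they have $\beta_1^{(2)}>0$. Groups which split over $\mathbb Z$ may have Dehn twists, and these give unbounded families of couplings. We show that a hyperbolic group with neither feature is rigid.

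THEOREM (3.1). *Let $\Gamma$ be a non-elementary hyperbolic group with $\beta_1^{(2)}(\Gamma)=0$ which does not split over a virtually cyclic subgroup. Then there is a locally compact second countable group $G$ with the following property. A countable group is ME to $\Gamma$ if and only if it has a homomorphism to $G$ with finite kernel whose image is a lattice. Every coupling with $\Gamma$ maps equivariantly to $G$.*

*Example* 1.2. The theorem applies to the following groups.

1. The mapping tori $F_n\rtimes_\varphi\mathbb Z$ with $\varphi$ atoroidal and fully irreducible. Their boundary is a Menger curve [KK], so they do not split.
2. More generally, hyperbolic groups whose boundary is a Menger curve or a sphere of dimension at least two, and which virtually have an infinite finitely generated normal subgroup of infinite index. These have $\beta_1^{(2)}=0$ by [Ga].
3. Infinite hyperbolic Kazhdan groups, and uniform lattices in rank one simple Lie groups not locally isomorphic to $\mathrm{SL}_2(\mathbb R)$.

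COROLLARY 1.3. *Let $\Gamma$ be as in the theorem. Every hyperbolic group ME to $\Gamma$ is quasi-isometric to $\Gamma$. Unless $\Gamma$ is, up to finite groups, a lattice in a rank one Lie group, the same holds for every countable group ME to $\Gamma$ whose finite subgroups have bounded order.*

The main step says that integrability is automatic, with a bound independent of the coupling.

THEOREM (6.2). *Let $\Gamma$ be as above and let $\Lambda$ be any hyperbolic group. There is a constant $A$ such that every coupling of $\Gamma$ with $\Lambda$ has a $\Lambda$-fundamental domain whose cocycle has average word length at most $A$ on each generator of $\Gamma$.*

The proof borrows several ideas. Pulling back walls from a hyperbolic target and counting their singularities goes back to Rips and Sela [RS] and Delzant [De]. Our random walls are a substitute for Mineyev's bicombing [Mi], which entered ME theory in [MMS]. The use of compactly supported cohomology in Lemma 7.1 follows Lazarovich [La], and the use of $L^1$-bounds there follows [BFS1]. Lemma 4.1 is related to the indecomposability theorem of Alvarez and Gaboriau [AG]. The last section is Furman's construction, in the simplified form of [BFS1]. The principal new ingredient is Proposition 4.2, which compares two independent copies of a random wall.

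*Open questions.*

1. Can $\beta_1^{(2)}=0$ be replaced by measurable free indecomposability in the sense of [AG]?
2. Which parts of the JSJ decomposition of a hyperbolic group with $\beta_1^{(2)}=0$ are ME invariant?

## 2. Definitions, notations and some basic properties

*Couplings as random maps.* In a coupling $(\Omega,m)$ the group $\Gamma$ acts on the left and $\Lambda$ on the right. Let $X$ be a fundamental domain for $\Lambda$ and $Y$ one for $\Gamma$. Each $\omega$ determines maps $f=f_\omega:\Gamma\to\Lambda$ and $g=g_\omega:\Lambda\to\Gamma$ by
$$p^{-1}\omega f(p)\in X,\qquad g(z)^{-1}\omega z\in Y .$$
Replacing $\omega$ by $\gamma\omega\lambda^{-1}$ replaces $f$ by $\lambda f(\gamma^{-1}\cdot)$ and $g$ by $\gamma g(\lambda^{-1}\cdot)$. Conversely, measurable families with this equivariance come from the domains $X=\{f(1)=1\}$ and $Y=\{g(1)=1\}$. We call $\Gamma$ the *source* and $\Lambda$ the *target*.

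For an invariant measurable function $k(\omega,p,z)\ge0$ we have the *mass transport* identity
$$\int_X\sum_{z\in\Lambda}k(\omega,1,z)\,dm=\int_Y\sum_{p\in\Gamma}k(\omega,p,1)\,dm ,$$
since both sides equal $\int_\Omega k(\omega,1,1)\,dm$. We use the same name for the corresponding identity for a single probability measure-preserving action. The *density* of an equivariant set of source points is the measure of the set of $\omega\in X$ for which it contains $1$. For target points we use $Y$.

Word metrics are written $|a-b|$, and cardinalities $\#$. We call $f$ *$A$-integrable* if $\int_X|f(s)-f(1)|\,dm\le A\,m(X)$ for every generator $s$, and similarly for $g$. The dual $\check\Omega$ and the composition $\Omega\times_\Lambda\Omega'$ are as in [Fu, §2]. The ratio $m(Y)/m(X)$ is multiplicative under composition.

*Hyperbolic groups.* We write $(a|b)_z$ for the Gromov product, omit $z$ when $z=1$, and let $\delta$ be the constant in the four point inequality. We fix a visual metric $v$ on the union of the group and its boundary, so that for $a\ne b$
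$$C_0^{-1}e^{-\alpha(a|b)}\le v(a,b)\le C_0e^{-\alpha(a|b)} .$$
Put $v_x(a,b)=v(x^{-1}a,x^{-1}b)$. The letter $c$ denotes constants depending only on $\delta,\alpha,C_0$. The letter $C$ denotes constants which may also depend on the groups and on parameters already fixed, but never on a coupling. A *center* of a triple is a vertex within $c$ of the three sides of a geodesic triangle on it.

Let $P=P_D(\Gamma)$ be the Rips complex. We take $D$ so large that $P$ is contractible, and that so is $P_D(Z)$ whenever $Z$ is the union of all geodesics between the points of a finite set. This is possible because such sets $Z$ are uniformly quasiconvex. In Sections 4–6 cochains on $P$ have coefficients in $\mathbb Z/2$ and are identified with sets of simplices. The coboundary is $d$.

A group $\Gamma$ as in the theorem is one-ended and not virtually Fuchsian, because $\beta_1^{(2)}=0$. By [BM], [Sw] and [Bo], its boundary is connected and locally connected and has no local cut points. Hence:

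$(*)$ *The complement of any two points in $\partial\Gamma$ is path connected.*

We use the absence of splittings only through $(*)$.

Let $\Gamma_0$ be the maximal finite normal subgroup of $\Gamma$. The group $\bar\Gamma=\Gamma/\Gamma_0$ has the same boundary, has $\beta_1^{(2)}=0$, and has no nontrivial finite conjugacy class.

LEMMA 2.1. *Let $\Omega$ be a self coupling of $\Gamma$. Let $\Omega\to\Omega'$ be an equivariant measure-preserving map to a $\sigma$-finite space on which $\Gamma_0$ acts trivially on both sides. Then $\Omega'$ is a self coupling of $\bar\Gamma$.*

*Proof.* Almost every left or right orbit in $\Omega$ meets a given set of finite measure finitely often. So both actions on $\Omega'$ have finite stabilizers and measurable transversals. The left stabilizer in $\bar\Gamma$ is a right invariant function. Its distribution is a finite conjugation invariant measure on the countable set of finite subgroups, so it is concentrated on the trivial subgroup. The same holds on the right. The transversals have finite measure because those in $\Omega$ do. $\square$

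## 3. The main result and an outline of its proof

THEOREM 3.1. *Let $\Gamma$ be a non-elementary hyperbolic group with $\beta_1^{(2)}(\Gamma)=0$ which does not split over a virtually cyclic subgroup. There are a locally compact second countable group $G$ and a homomorphism $\iota:\Gamma\to G$, with finite kernel and image a lattice, such that:*

1. *Every self coupling $\Omega$ of $\Gamma$ has an essentially unique measurable map $\Phi:\Omega\to G$ with $\Phi(\gamma\omega\gamma')=\iota(\gamma)\Phi(\omega)\iota(\gamma')$.*
2. *For every coupling $\Sigma$ of $\Gamma$ with a countable group $\Lambda$ there are a homomorphism $\rho:\Lambda\to G$, with finite kernel and image a lattice, and a measurable map $\Psi:\Sigma\to G$ with $\Psi(\gamma x\lambda)=\iota(\gamma)\Psi(x)\rho(\lambda)$.*

*Outline of the proof.* There are four steps.

*Step* 1. *Closing up walls.* Each target point $z$ defines a wall in the source, made of the edges whose image passes by $z$. The wall may be infinite, but it has finite coboundary. Using $\beta_1^{(2)}=0$ we replace it by a finite wall with the same coboundary (Section 4).

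*Step* 2. *Uniform integrability.* By $(*)$ the finite wall can be chosen of size linear in its coboundary (Section 5). The new walls determine an integrable map $f$ (Section 6).

*Step* 3. *Compactness.* For self couplings, the integrable maps $f$ and $g$ are almost inverse to each other, uniformly in the coupling (Section 7).

*Step* 4. *Construction of $G$.* Self couplings thus form a compact convex semigroup, up to joinings. Averaging produces an absorbing coupling, which turns out to be a locally compact group (Section 8).

## 4. Random walls

Let $\Gamma$ act on a probability space $(Z,\mu)$, preserving the measure. A *marked family* is a measurable family of cochains $w_{\gamma,j}(x)$ on $P$, indexed by a *mark* $\gamma\in\Gamma$ and a label $j$ in a countable set, such that $w_{\gamma'\gamma,j}(\gamma'x)=\gamma'w_{\gamma,j}(x)$. It is *locally finite* if almost surely each simplex belongs to finitely many members. The members themselves may be infinite.

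LEMMA 4.1. *Let $(w_{\gamma,j})$ be a locally finite marked family of closed $1$-cochains. Then $w_{\gamma,j}=dA_{\gamma,j}$ for a locally finite marked family of sets of vertices.*

*Suppose moreover that $\mathcal F$ is an invariant $\sigma$-algebra, and that the number $n(e)$ of members containing an edge $e$ has finite conditional expectation on $\mathcal F$ for every $e$. Then so does the number of sets $A_{\gamma,j}$ containing a given vertex.*

*Proof.* It suffices to prove the second statement, since $\mathcal F$ may be the whole $\sigma$-algebra.

Let $M=L^\infty(Z)\rtimes\Gamma$ and let $\mathcal U(M)$ be its algebra of affiliated operators. Let $\mathcal L$ be the space of measurable functions $\xi(x,\gamma)$ which are square summable in $\gamma$ for a.e. $x$. Each is the product of a measurable function of $x$ and an element of $L^2(Z\times\Gamma)=L^2(M)$, so $\mathcal L\subset\mathcal U(M)$. An element $\xi\in\mathcal L$ defines an equivariant family of functions on $\Gamma$ by
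$$u_\gamma(p)=(p\xi)(x,\gamma)=\xi(p^{-1}x,p^{-1}\gamma).$$

Write $w_{\gamma,j}=dB_{\gamma,j}$ with $\gamma\notin B_{\gamma,j}$. For each $j$,
$$b_j(p)(x,\gamma)=1_{B_{\gamma,j}}(p)-1_{B_{\gamma,j}}(1)$$
is a cocycle $\Gamma\to\mathcal L$. Since $\beta_1^{(2)}(\Gamma)=0$, we have $H^1(\Gamma,\mathcal U(\Gamma))=0$ [PT]. The ring $\mathcal U(\Gamma)$ is von Neumann regular, so $\mathcal U(M)$ is flat over it. As $\Gamma$ is finitely presented, $H^1(\Gamma,\mathcal U(M))=0$. Thus $b_j(p)=(p-1)\xi_j$ for some $\xi_j\in\mathcal U(M)$. We must show that $\xi_j\in\mathcal L$.

We use the pruning argument of [BLS]. Multiplying $Z$ by a Bernoulli shift, and adding that factor to $\mathcal F$, we may assume that the action on $\mathcal F$ is free. Let $h>0$ be such that every finite set $F$ of vertices has at least $h\,\#F$ outgoing edges. Call an edge $e$ *good* if $\mathbb E(n(e)\mid\mathcal F)\le R$.

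Remove, equivariantly and $\mathcal F$-measurably, finite sets $F$ having fewer than $\frac h4\#F$ good edges to the vertices not yet removed. Continue by countable exhaustion until no such set remains. An edge leaving a removed set is either bad, or was counted when the first of its endpoints was removed. By mass transport, the density $\nu$ of removed vertices satisfies
$$h\nu\le 2\cdot(\text{density of bad edges})+h\nu/2 .$$
So $\nu\to0$ as $R\to\infty$. The remaining vertices and the good edges between them form a graph $\mathcal G$ with Cheeger constant at least $h/4$.Let $B=\{1\in\mathcal G\}$. For a neighbour $s$ of $1$, let $B_s$ be the event that the edge $\{1,s\}$ is in $\mathcal G$, and put $a_s=1_{B_s}(s-1)\in M$. Mass transport and Cheeger's inequality on $\mathcal G$ give
$$\|1_B\xi\|^2\le C\sum_s\|a_s\xi\|^2\qquad(\xi\in L^2(M)).$$
Hence $1_B=\sum_s t_sa_s$ for some $t_s\in M$. Therefore $1_B\xi_j=\sum_s t_s1_{B_s}b_j(s)$ lies in $L^2(M)$, and
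$$\sum_j\|1_B\xi_j\|^2\le C\sum_s\mathbb E\big(1_{B_s}n(\{1,s\})\big)\le CR .$$

Let $R\to\infty$. We obtain functions $u_{\gamma,j}$ with the same increments as $1_{B_{\gamma,j}}$, such that $\sum_{\gamma,j}|u_{\gamma,j}(1)|^2$ has finite conditional expectation. By mass transport each $u_{\gamma,j}$ is square summable on $\mathcal G$, and $\mathcal G$ is infinite with probability tending to one. So $u_{\gamma,j}$ is $\pm$ the indicator function of $B_{\gamma,j}$ or of its complement. Let $A_{\gamma,j}$ be its support. $\square$

PROPOSITION 4.2. *Let $(w_{\gamma,j})$ be a locally finite marked family of $1$-cochains with finite coboundaries. Then almost surely each $dw_{\gamma,j}$ is the coboundary of a finite $1$-cochain.*

*Proof.* There are only countably many finite $2$-cochains. So fix a label $j$, omitted from now on, and a finite $2$-cochain $\kappa$ such that $E=\{x:dw_1(x)=\kappa\}$ has positive measure. We must find a finite primitive of $\kappa$.

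Over $Z\times Z$ consider the marked family
$$\tilde w_\gamma(x,x')=\begin{cases}w_\gamma(x)+w_\gamma(x')&\text{if }x,x'\in\gamma E,\\ \emptyset&\text{otherwise.}\end{cases}$$
It is closed and locally finite. By Lemma 4.1, $\tilde w_\gamma=dA_\gamma$ with $(A_\gamma)$ locally finite. Consequently
$$\mathbb P(p\in A_1)=\mathbb P(1\in A_{p^{-1}})\longrightarrow0\qquad(p\to\infty).$$
In the same way $\mathbb P(e\in w_1)\to0$ as the edge $e$ tends to infinity.

Now condition on $x,x'\in E$; they remain independent. Fix a cochain $w_0$ with $dw_0=\kappa$. Write $w_1(x)=w_0+d\phi_x$ with $\phi_x:\Gamma\to\mathbb Z/2$ and $\phi_x(1)=0$. Then $\phi_x+\phi_{x'}$ differs from $1_{A_1}$ by a constant. So there is a finite set outside which the following hold.

- For any two vertices $p,q$, the random bit $\phi_x(p)+\phi_x(q)$ agrees with an independent copy of itself with probability greater than $3/4$. It therefore takes a single value $a(p,q)$ with probability greater than $3/4$.
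- Each edge belongs to $w_1(x)$ with probability less than $1/4$.

Fix a vertex $p_0$ outside this finite set, and put $a(p)=a(p,p_0)$. Extend $a$ arbitrarily to $\Gamma$. For an edge $e=\{p,q\}$ outside the finite set, there is with positive probability an $x$ for which
$$\phi_x(p)+\phi_x(p_0)=a(p),\qquad \phi_x(q)+\phi_x(p_0)=a(q),\qquad w_1(x)(e)=0 .$$
These imply $w_0(e)=a(p)+a(q)$. So $w_0+da$ is a finite primitive of $\kappa$. $\square$

## 5. A linear inequality for finite walls

PROPOSITION 5.1. *For every finite $1$-cochain $w$ on $P$ there is a $1$-cochain $w'$ with $dw'=dw$ and $\#w'\le C\,\#dw$.*

*Proof.* Let $H$ be the set of vertices of the triangles in $dw$; we may assume $H\neq\emptyset$. For a large constant $R$, chosen below, let $V$ be the set of vertices $x$ for which one of the following holds:

- $x$ is within $R$ of $H$;
- three points of $H$ have pairwise Gromov products at most $R$ at $x$.

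We show that $\#V\le C\,\#H$, and that $w$ is a coboundary away from $V$.

*The size of $V$.* A vertex of the second kind is within $R+c$ of a center of a triple in $H$. It is therefore within $R+c$, for a larger $c$, of the point at distance $(h|h')$ from $1$ on $[1,h]$, for some distinct $h,h'\in H$.

Order $H$ greedily. Take any $h_1$, and choose $h_j$ among the remaining points so as to minimize $t_j=\max_{i<j}(h_i|h_j)$. The numbers $t_j$ are nondecreasing. Let $o_j$ be the point at distance $\lfloor t_j\rfloor$ from $1$ on $[1,h_j]$.

Given $h\ne h'$, put $t=(h|h')$. Let $H_0$ be the initial segment consisting of $h_1$ and the $h_j$ with $t_j\le t+\delta$. Every point of $H\setminus H_0$ has product greater than $t+\delta$ with some point of $H_0$. Let $n,n'\in H_0$ be such points for $h,h'$, with $n=h$ if $h\in H_0$, and likewise for $n'$. The four point inequality gives $n\ne n'$ and $(n|n')\ge t-2\delta$. If $h_j$ is the later of $n,n'$, then
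$$t-2\delta\le t_j\le t+\delta,\qquad (h_j|h)\ge t-\delta .$$
So $o_j$ is within $c$ of the point at distance $t$ on $[1,h]$. Thus $V$ lies in a bounded neighbourhood of $H\cup\{o_j\}$, as required.

*A primitive outside $V$.* Choose $r_0>0$ such that $\partial\Gamma$ has three points at mutual distances at least $4r_0$. Choose $r_1>0$ such that $v_y\geq r_0$ implies $v_x\ge r_1$ whenever $|x-y|\le1$.

There is $r_2\in(0,r_1)$ with the following property. For all $p,q\in\Gamma\cup\partial\Gamma$, any two boundary points at distance at least $r_1$ from $\{p,q\}$ are joined by a path in $\partial\Gamma$ at distance at least $r_2$ from $\{p,q\}$. Indeed, by $(*)$ and local path connectedness, some $r_2$ works in a neighbourhood of each such quadruple, and the set of quadruples is compact.

Take $R$ so large that for every $x\notin V$:

- $H$ lies within $v_x$-distance $r_2/2$ of two of its points $p,q$;
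- a ray from $x$ to a point $\xi$ with $v_x(\xi,H)\ge r_2/2$ avoids $H$.

For such $x$ and $\xi$, let $\phi(x,\xi)$ be the sum of $w$ along a ray from $x$ to $\xi$. Two rays which stay $c$-close span a ladder of triangles of $P$. If the rays avoid $H$, none of these triangles is in $dw$. Since $w$ is finite, it follows that $\phi(x,\xi)$ is independent of the ray and locally constant in $\xi$. It also follows that
$$\phi(x,\xi)=w(\{x,y\})+\phi(y,\xi)$$
whenever $|x-y|=1$ and both sides are defined.

For $x\notin V$ choose $\xi_x$ with $v_x(\xi_x,\{p,q\})\ge2r_0$, so that $v_x(\xi_x,H)\ge r_0$. Put $\phi(x)=\phi(x,\xi_x)$. If $y\notin V$ and $|x-y|=1$, then $\xi_x$ and $\xi_y$ are both at $v_x$-distance at least $r_1$ from $H$. They are therefore joined by a path at distance at least $r_2/2$ from $H$. Hence
$$\phi(x)=\phi(x,\xi_y)=w(\{x,y\})+\phi(y).$$

Extend $\phi$ by zero on $V$. An edge of $P$ at distance greater than $D$ from $V$ spans a fan of triangles with a geodesic outside $V$. So $w'=w+d\phi$ vanishes on that edge, and $\#w'\le C\,\#V$. $\square$

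## 6. Integrability of couplings

*Random projections.* Let $\Lambda$ be an infinite hyperbolic group. Fix a large integer $R$, list the sphere of radius $R$ as $s_1,\dots,s_k$, and let $\theta$ be uniformly distributed in $[1,2]$. Put $\pi(a)=a$ if $|a|\le R$. Otherwise let $\pi(a)$ be the first $s_i$ with $v(a,s_i)\le\theta C_0e^{-\alpha R}$.

Such a point exists, and $\pi(a)$ is within $c$ of the point at distance $\min(|a|,R)$ from $1$ on $[1,a]$. So there is a constant $c_1$, independent of $R$, such that:

- (P1) $|\pi a-\pi b|\le|a-b|+c_1$;
- (P2) $|\pi a-\pi b|\le c_1$ if $(a|b)\ge R$;
- (P3) $|\pi a-\pi b|\geq 2R-c_1$ if $1\in[a,b]$ and $|a|,|b|\ge R$.

We take $R>c_1$. In addition,

- (P4) $\mathbb P_\theta(\pi a\ne\pi b)\le Ce^{-\alpha(a|b)}$.

This is trivial unless $|a|,|b|>R$. In that case $\pi a\ne\pi b$ forces the threshold to lie between $v(a,s_i)$ and $v(b,s_i)$ for some $i$, which has probability at most $Cv(a,b)$.

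Put $\pi_z(a)=z\pi(z^{-1}a)$. Let $Z(a_0,a_1,a_2)$ be the set of $z$ such that $(a_0|a_1)_z<R$ and the three points $\pi_z(a_i)$ are distinct.

LEMMA 6.1. *If $o$ is a center of the triple, then for all $r\ge0$*
$$\mathbb E_\theta\,\#\{z\in Z(a_0,a_1,a_2):|z-o|\ge r\}\le Ce^{-\alpha r}.$$

*Proof.* The points with $(a_0|a_1)_z<R$ lie within $R+c$ of $[a_0,a_1]$. So boundedly many of them are at each given distance from $o$. For such a point, one of $(a_0|a_2)_z$ and $(a_1|a_2)_z$ is at least $|z-o|-C$. Apply (P4) and sum the geometric series. $\square$

Define
$$W(a,b)=\{z:|\pi_za-\pi_zb|>c_1\}.$$
This set is symmetric in $a,b$ and equivariant. It is finite by (P2), and $\#W(a,b)\ge|a-b|-2R$ by (P3). Regard it as a $\mathbb Z/2$-valued function of $z$. The sum of the three sets attached to a triple vanishes at $z$ whenever two of the three projections coincide. So (P2) and Lemma 6.1 give
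$$\mathbb E_\theta\,\#\big(W(a_0,a_1)+W(a_1,a_2)+W(a_0,a_2)\big)\le C. \tag{6.1}$$

THEOREM 6.2. *Let $\Gamma$ be as in Theorem 3.1 and let $\Lambda$ be hyperbolic. There is $A=A(\Gamma,\Lambda)$ such that every coupling of $\Gamma$ with $\Lambda$ has a $\Lambda$-fundamental domain for which $f$ is $A$-integrable.*

*Proof.* Start with arbitrary fundamental domains and their maps $f,g$. Normalize so that $m(X)=1$, and work over the probability space $(\Omega/\Lambda)\times[1,2]$, where $\Gamma$ acts trivially on $\theta$.

For $z\in\Lambda$ let $w_z$ be the set of edges $\{p,q\}$ of $P$ with $z\in W(f(p),f(q))$. Give $w_z$ the mark $g(z)$ and the label $f(g(z))^{-1}z$, and assign the empty cochain to unused indices. This is a locally finite marked family.

By (6.1), each triangle belongs on average to at most $C$ of the sets $dw_z$. By mass transport, every $dw_z$ is almost surely finite. Propositions 4.2 and 5.1 let us choose, measurably and equivariantly, cochains $\eta_z$ with
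$$d\eta_z=dw_z,\qquad\#\eta_z\le C\,\#dw_z .$$
Put $\eta(e)=\{z:e\in\eta_z\}$. Mass transport again gives
$$\int_X\mathbb E_\theta\,\#\eta(e)\,dm\le C. \tag{6.2}$$

Apply Lemma 4.1 to the closed family $w_z+\eta_z$, with $\mathcal F$ the $\sigma$-algebra of $\Omega/\Lambda$. We obtain equivariant finite sets $u(p)\subset\Lambda$ such that $\mathbb E_\theta\,\#u(p)<\infty$ almost everywhere, and
$$u(p)+u(q)=W(f(p),f(q))+\eta(e)\qquad\text{for } e=\{p,q\}.$$

Define functions on $\Lambda$ by
$$N_p(a)=\mathbb E_\theta\,\#\big(u(p)+W(f(p),a)\big),\qquad M_p(b)=\sup_{a\in\Lambda}\big(|b-a|-2N_p(a)\big).$$
Since $N_p(a)\ge|f(p)-a|-2R-\mathbb E_\theta\#u(p)$, the supremum is finite and attained. Also $M_p(b)\to\infty$ as $b\to\infty$. By (6.1), $|N_p-N_q|\le\mathbb E_\theta\#\eta(e)+C$ everywhere on $\Lambda$. Hence
$$\sup_\Lambda|M_p-M_q|\le2\,\mathbb E_\theta\,\#\eta(e)+C. \tag{6.3}$$

Fix an integer $r>2\delta$. We claim that if $o$ minimizes $M_p$, then
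$$M_p(b)\ge M_p(o)+|b-o|-3r\qquad(b\in\Lambda). \tag{6.4}$$
We may assume $|b-o|>r$. Let $o'$ be at distance $r$ from $o$ on $[o,b]$, and let $a$ attain the supremum defining $M_p(o')$. From $M_p(o')\ge M_p(o)$ we get $|o'-a|\ge|o-a|$, so $(a|o')_o\le r/2$. As $(b|o')_o=r$, the four point inequality gives $(a|b)_o<r$. Thus
$$|b-a|\ge|b-o|+|o-a|-2r\ge|b-o|+|o'-a|-3r ,$$
which proves (6.4).

Choose a minimizer $f'(p)$ of $M_p$, measurably and equivariantly. By (6.3) and (6.4),
$$|f'(p)-f'(q)|\le2\,\mathbb E_\theta\,\#\eta(e)+C .$$
By (6.2), the fundamental domain $\{f'(1)=1\}$ has the required property. $\square$

## 7. Self couplings of $\Gamma$ are uniformly tight

In this section $\Lambda=\Gamma$. By Theorem 6.2, applied to a self coupling and to its dual, we can make both $f$ and $g$ integrable.

LEMMA 7.1. *Every self coupling satisfies $m(X)=m(Y)$. Normalize this number to be $1$. For all $A$ and $\varepsilon>0$ there is $L$ such that, if $f$ and $g$ are $A$-integrable, the target points at distance greater than $L$ from $f(\Gamma)$ have density at most $\varepsilon$.*

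*Proof.* Here we use rational coefficients. The compactly supported cohomology of any contractible Rips complex is $H^*(\Gamma,\mathbb Q\Gamma)$. It is nonzero in some degree $n$ [BM], and $n\ge2$ because $\Gamma$ is one-ended. So there is a finitely supported alternating $n$-cocycle $\kappa$ on $P_{D+c_1}$ whose restriction to $P$ has no finitely supported primitive.

Write $\kappa=d\beta$, and extend $\beta$ by zero to all $n$-tuples. Take $R$ so large that the simplices in the support of $\kappa$ lie in the ball of radius $R-1$. Put
$$K(a_0,\dots,a_n)=d\beta(\pi a_0,\dots,\pi a_n).$$
This is a cocycle defined on all tuples, and it agrees with $\kappa$ on $P$ by (P1). It vanishes if two of the $\pi a_i$ coincide. By (P2) it also vanishes if $(a_i|a_j)\ge R$ for all $i\neq j$. Let $K_z$ be its translate by $z$. Then
$$\{z:K_z(a_0,\dots,a_n)\ne0\}\subset\bigcup_{i,j,k\ \text{distinct}}Z(a_i,a_j,a_k). \tag{7.1}$$
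By Lemma 6.1, this set has expected size at most $C$.

*Claim. For a.e. $(\omega,\theta)$ and every $z$, some $n$-simplex $\sigma$ of $P$ has $K_z(f\sigma)\neq0$.*

We work with ordered chains. By the acyclic carrier theorem there is an equivariant chain map $S$, from chains on all tuples to chains on $P$, which is the identity in degree zero and carries each tuple into the Rips complex of the union of the geodesics between its entries. Define a homotopy $H$ between the identity and $S$ inductively, by letting $H(x)$ be the cone from the first entry of $x$ over $x-Sx-H\partial x$. In degrees at most $n$, both $Sx$ and $Hx$ have at most $C(1+\operatorname{diam}x)$ terms. Let $T$ be the prism homotopy between the identity and $fg$.

Suppose that $K_z\circ f$ vanishes on $P$. Then for every $n$-simplex $\tau$ of the target Rips complex,
$$K_z(\tau)=K_z(fSg\tau)+\zeta_z(\partial\tau)=\zeta_z(\partial\tau),\qquad\text{where }\ \zeta_z=K_z\circ(fHg+T).$$
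For a fixed $(n-1)$-simplex $\tau'$, (7.1) gives
$$\mathbb E_\theta\,\#\{z:\zeta_z(\tau')\ne0\}\le C(1+\operatorname{diam}g\tau').$$
The right side is integrable over $Y$. By mass transport, every $\zeta_z$ almost surely has finite support on the Rips complex. After antisymmetrizing, this contradicts the choice of $\kappa$. The Claim follows.

The Claim, (7.1) and mass transport give $m(Y)\le C\,m(X)$ for every self coupling. Applying this to the composition powers of a coupling and of its dual yields $m(X)=m(Y)$.

In the same way, the density in the statement is at most
$$\sum_{\sigma\ni1}\int_X\mathbb E_\theta\,\#\{z:K_z(f\sigma)\neq0,\ |z-f(1)|>L\}\,dm .$$
The set where $\operatorname{diam}f\sigma>L/2$ has measure at most $CA/L$, and on it the integrand is at most $C$. Elsewhere the integrand is at most $Ce^{-\alpha L/2}$, by Lemma 6.1. $\square$

LEMMA 7.2. *For every $\varepsilon>0$ there is a finite set $F\subset\Gamma$ with the following property. For each $R$ there is $K$ such that, for every probability measure-preserving action on $(Z,\mu)$ and every measurable $b:Z\to\Gamma$,*
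$$\mu\{x:\ |b(x)|>K,\ \ |b(\gamma x)-\gamma b(x)|\le R\ \text{ for all }\gamma\in F\}\le\varepsilon .$$

*Proof.* Cover $\Gamma\cup\partial\Gamma$ by two closed sets $O_1,O_2$, each omitting a boundary point. Take an integer $N\geq2/\varepsilon$. Using powers of a loxodromic element with both fixed points outside $O_j$, choose $N$ pairwise disjoint translates $\gamma_{j,i}O_j$. Let $F=\{\gamma_{j,i}\}$.

For large $K$ and fixed $j$, the $R$-neighbourhoods of the sets $\gamma_{j,i}\{a\in O_j:|a|>K\}$ are still pairwise disjoint. So the part of the displayed set on which $b\in O_j$ has $N$ disjoint translates. Its measure is at most $1/N$. $\square$

PROPOSITION 7.3. *For all $A$ and $\varepsilon>0$ there is $L$ such that, in every normalized self coupling with $A$-integrable $f$ and $g$, each of the sets*
$$\{z:|z-fg(z)|>L\},\qquad\{p:|p-gf(p)|>L\}$$
*has density at most $5\varepsilon$.*

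*Proof.* By symmetry it suffices to treat the first set. Let $L_0$ be given by Lemma 7.1, and put $\varepsilon'=\varepsilon/\#B(1,L_0)$. Let $F$ be given by Lemma 7.2 for $\varepsilon'$. We choose further constants in the following order, each depending only on $A$ and $\varepsilon$.

1. $R_1$, such that $|f(p\gamma^{-1})-f(p)|\le R_1$ for all $\gamma\in F$, outside a source set of density $\varepsilon'$.
2. $R_2$, such that $g$ maps $B(z,L_0+R_1)$ into $B(g(z),R_2)$, outside a target set of density $\varepsilon$.
3. $K$, such that outside a source set of density $\varepsilon'$, the inequalities $|gf(p\gamma^{-1})-gf(p)|\le2R_2$ for $\gamma\in F$ imply $|p-gf(p)|\le K$. This is Lemma 7.2 for the function $b=gf(1)$ on $\Omega/\Gamma$, since $b(\gamma\omega)=\gamma\,g_\omega f_\omega(\gamma^{-1})$.
4. $R_3$, such that $f$ maps $B(p,K+R_2)$ into $B(f(p),R_3)$, outside a source set of density $\varepsilon'$.

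By mass transport, the $L_0$-neighbourhood of the image of the three exceptional source sets has density at most $3\varepsilon$. So outside a target set of density $5\varepsilon$, the point $z$ is not exceptional and lies within $L_0$ of $f(p)$ for some non-exceptional $p$. Then (1)–(3) give $|p-g(z)|\le K+R_2$, and (4) gives $|z-fg(z)|\le L_0+R_3$. $\square$

## 8. Construction of the group $G$

In this section we replace $\Gamma$ by $\bar\Gamma$. All couplings are normalized self couplings. A *factor map* is an equivariant measure-preserving map. A *joining* of $\Omega_1$ and $\Omega_2$ is an invariant measure on $\Omega_1\times\Omega_2$ with the given marginals. We write $\Omega_1\sim\Omega_2$ if a joining exists. Relatively independent products show that $\sim$ is an equivalence relation. It respects composition and convex combinations.

*A compact set of couplings.* Let $\mathcal K_A$ be the set of $\Gamma\times\Gamma$-invariant measures on the space of pairs $(f,g)\in\Gamma^\Gamma\times\Gamma^\Gamma$ which give mass one to $X=\{f(1)=1\}$ and to $Y=\{g(1)=1\}$, and for which $f$ and $g$ are $A$-integrable. We give this convex set the topology of weak convergence of the restrictions to $X$. It has the following properties.

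- (K1) For a fixed $A\ge1$, every coupling has a factor in $\mathcal K=\mathcal K_A$.
- (K2) Each $\mathcal K_A$ is compact. The joinings of its members form a compact set, on which the marginals are continuous. In particular $\sim$ is closed.
- (K3) Composition induces a continuous map $\mathcal K_A\times\mathcal K_A\to\mathcal K_{A^2}$.

Property (K1) is Theorem 6.2.

For (K2), Proposition 7.3 says that each of $X,Y$ is covered, up to a small measure, by boundedly many translates of the other. Together with integrability, this makes every coordinate $f(p)$ and $g(z)$ uniformly tight on $X$ and on $Y$. So limits exist and lose no mass, and the integral bounds pass to the limit by Fatou's lemma. For a joining, apply Proposition 7.3 also to the pairs $(f_1,g_2)$ and $(f_2,g_1)$.

For (K3), the composition maps to the pair $(f_2f_1,g_1g_2)$. On the fundamental domain $X_1\times X_2$ the two factors are independent, so the integrability constants multiply. The pair is a continuous function of the two factors.

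Call a coupling *reduced* if its only self joining is the diagonal one.

LEMMA 8.1. *Every member of $\mathcal K$ has a reduced factor. If $E$ is reduced and $\Omega\sim E$, there is a unique factor map $\Omega\to E$.*

*Proof.* The self joinings of $\Omega\in\mathcal K$ define a convex semigroup of contractions of $L^2(\Omega)$, which is weakly compact by (K2). By the Alaoglu–Birkhoff ergodic theorem it contains the orthogonal projection onto the common fixed vectors.

A function is fixed exactly when it takes equal values on the two coordinates of every self joining. So the fixed vectors form the $L^2$-space of an invariant $\sigma$-algebra. This $\sigma$-algebra is $\sigma$-finite, because the projection comes from a joining: the images of the functions $1_{X\gamma}$ are square integrable and sum to $1$. By Lemma 2.1 the corresponding factor is a coupling. Each of its self joinings lifts to one of $\Omega$, and hence is diagonal.

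Now let $J$ be a joining of $\Omega$ with a reduced coupling $E$. The relatively independent square of $J$ over $\Omega$ gives a self joining of $E$, so $J$ is the graph of a map. Two factor maps also give a self joining of $E$, so they agree. $\square$

LEMMA 8.2. *There are a reduced coupling $E$ and a dense sequence $(\Omega_j)$ in $\mathcal K$ such that $E\times_\Gamma E\sim E$ and $E\times_\Gamma\Omega_*\sim E$, where $\Omega_*=\sum_{j\geq1}2^{-j}\Omega_j$.*

*Proof.* Take any dense sequence. Let $\Omega^{(n)}\in\mathcal K$ be a factor of the $n$-th composition power of $\Omega_*$. Put $E_N=\frac1N\sum_{n=1}^N\Omega^{(n)}$, and let $E$ be a limit point of this sequence. We have
$$E_N\times_\Gamma\Omega_*\sim\frac1N\sum_{n=2}^{N+1}\Omega^{(n)},$$
so (K2) and (K3) give $E\times_\Gamma\Omega_*\sim E$. It follows that $E\times_\Gamma E_N\sim E$ for all $N$, and in the limit $E\times_\Gamma E\sim E$. Finally, replace $E$ by a reduced factor. $\square$

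Let $m$ now denote the measure on $E$. Say that $E$ *absorbs* $\Omega$ if $E\times_\Gamma\Omega\sim E$. In that case write $e\cdot\omega$ for the factor map of Lemma 8.1, and put $R_\omega(e)=e\cdot\omega$. Uniqueness of factor maps gives
$$(e\cdot e')\cdot\omega=e\cdot(e'\cdot\omega)\quad\text{a.e.} \tag{8.1}$$

LEMMA 8.3. *If $E$ absorbs $\Omega$, then $R_\omega$ is a measure-preserving automorphism of $E$ for a.e. $\omega$. The map $e\mapsto R_e$ is essentially injective on $E$.*

*Proof.* The map $(e,\omega)\mapsto(e\cdot\omega,\omega)$ is equivariant for the left, middle and right actions of $\Gamma$. The image measure is $\sigma$-finite, since the product of left fundamental domains in $E$ and $\Omega$ has a preimage of measure one.

The relatively independent square over this map is a measure on triples $(e_1,e_2,\omega)$. Divide by the right action on $\omega$, and forget $\omega$. This leaves a self joining of $E$, so $e_1=e_2$. Thus $R_\omega$ is essentially injective for a.e. $\omega$. The symmetric argument shows that $(e,e')\mapsto(e,e\cdot e')$ is essentially injective, which gives the last assertion.

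Put $\nu_\omega=(R_\omega)_*m$. This measure is left invariant, gives mass one to a left fundamental domain $Y\subset E$, and depends only on $\Gamma\omega$. Since multiplication is a factor map, $\int_Y\nu_e\,dm(e)=m$. By (8.1),
$$\nu_{e\cdot\omega}=(R_\omega)_*\nu_e\quad\text{a.e.} \tag{8.2}$$

First take $\Omega=E$. Let $e,e'$ be independent in $Y$. Then $e\cdot e'$ and $e'$ have the same law on $\Gamma\backslash E$. For a Borel set $B\subset Y$, (8.2) shows that the conditional expectation of $\nu_{e\cdot e'}(B)$ given $e'$ is $\nu_{e'}(B)$. These two bounded variables have equal $L^2$-norms, so they coincide. Hence
$$(R_{e'})_*\nu_e=(R_{e'})_*m\quad\text{a.e.}$$
For a.e. $e'$, the map $R_{e'}$ is injective on an $m$-conull set, and that set is $\nu_e$-conull for a.e. $e$. Therefore $\nu_e=m$ almost everywhere.

For general $\Omega$, the left side of (8.2) is now $m$ and the right side is $\nu_\omega$. $\square$

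Since $\Omega_j$ is absolutely continuous with respect to $\Omega_*$, Lemma 8.3 shows that the same multiplication defines a factor map $E\times_\Gamma\Omega_j\to E$. By density and (K1)–(K3), *$E$ absorbs every coupling.*

Let $\operatorname{Aut}(E,m)$ be the Polish group of measure-preserving automorphisms, acting on the right. Let $\iota:\Gamma\to\operatorname{Aut}(E,m)$ be the right action. For every coupling $\Omega$ put $\Phi_\Omega(\omega)=R_\omega$. Then
$$\Phi_\Omega(\gamma\omega\gamma')=\iota(\gamma)\Phi_\Omega(\omega)\iota(\gamma'),\qquad\Phi_E(e\cdot\omega)=\Phi_E(e)\Phi_\Omega(\omega).$$
By Lemma 8.3, the measure $\bar m=(\Phi_E)_*m$ is $\sigma$-finite. It is invariant under right multiplication by $\iota(\Gamma)$ and by a.e. $\Phi_\Omega(\omega)$. Define
$$G=\{h\in\operatorname{Aut}(E,m):\bar mh=\bar m\}.$$
This is a Borel subgroup. It contains $\iota(\Gamma)$ and almost all values of every $\Phi_\Omega$. In particular it carries $\bar m$.

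By Mackey's theorem [Ma, Theorem 7.1], a standard Borel group with a nonzero $\sigma$-finite invariant measure has a locally compact second countable group topology, with the same Borel sets, for which that measure is a Haar measure. This applies to $G$. As a coupling, $(G,\bar m)$ is isomorphic to $E$. So $\iota(\Gamma)$ has a fundamental domain of finite positive measure in $G$, and is therefore a lattice.

## 9. End of the proof of Theorem 3.1

We return to the original group $\Gamma$, and compose $\iota$ with $\Gamma\to\bar\Gamma$.

*Part* 1. By Lemma 2.1, $\Gamma_0\backslash\Omega/\Gamma_0$ is a self coupling of $\bar\Gamma$. So Section 8 provides $\Phi$.

If $\Phi'$ is another such map, then $\Phi'\Phi^{-1}$ is right invariant. Its distribution on $\Omega/\Gamma$ is a probability measure $\zeta$ on $G$, invariant under conjugation by $\iota(\Gamma)$. Since $G$ is unimodular, the image of $\bar m\times\zeta$ under $(h,k)\mapsto(h,kh)$ is a self joining of $G\cong E$. As $E$ is reduced, $\zeta=\delta_1$.

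*Part* 2. Apply Part 1 to $\Sigma\times_\Lambda\check\Sigma$. We get a map $F:\Sigma\times\Sigma\to G$ with
$$F(\gamma x\lambda,\gamma'y\lambda)=\iota(\gamma)F(x,y)\iota(\gamma')^{-1}.$$
The quotient of $\Sigma\times(\Gamma\backslash\Sigma)\times\Sigma$ by the diagonal action of $\Lambda$ is also a self coupling of $\Gamma$. Both $F(x,z)$ and $F(x,y)F(y,z)$ are equivariant maps on it, so they agree almost everywhere.

Fix a generic $y$, and put $\Psi(x)=F(x,y)$ and $\Psi'(z)=F(y,z)$. The $\Lambda$-invariance of $F(x,z)=\Psi(x)\Psi'(z)$ gives
$$\Psi(x)^{-1}\Psi(x\lambda)=\Psi'(z)\Psi'(z\lambda)^{-1}.$$
So both sides equal a constant $\rho(\lambda)$. The map $\rho$ is a homomorphism, and $\Psi(\gamma x\lambda)=\iota(\gamma)\Psi(x)\rho(\lambda)$.

Let $Q\subset G$ be compact. Each $\Gamma$-orbit meets $\Psi^{-1}(Q)$ in a bounded number of points, so $\Psi^{-1}(Q)$ has finite measure. Hence for a.e. $x$ only finitely many $\lambda$ satisfy $\Psi(x)\rho(\lambda)\in Q$. Thus $\rho$ has finite kernel and discrete image.

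The measure on $\Sigma/\Lambda$ pushes forward to a finite $\iota(\Gamma)$-invariant measure on $G/\rho(\Lambda)$. Averaging it over $G/\iota(\Gamma)$ gives a finite $G$-invariant measure. So $\rho(\Lambda)$ is a lattice. This proves Theorem 3.1. $\square$

Conversely, lattices in $G$ are ME to one another, and dividing by a finite normal subgroup does not change the ME class. This gives the statement in the introduction.

*Proof of Corollary* 1.3. We use [BFS2, Theorem A], which applies to non-elementary hyperbolic groups. Up to finite index and compact kernels, a lattice embedding of such a group is of one of three kinds: an irreducible lattice in a semisimple real Lie group, an $S$-arithmetic lattice, or a lattice in a totally disconnected group.

Since $\Gamma$ contains no $\mathbb Z^2$, either $G$ has a compact open subgroup, or it is, in the same sense, a rank one Lie group. In the first case every lattice whose finite subgroups have bounded order is uniform. In the second case the Lie group is not locally isomorphic to $\mathrm{SL}_2(\mathbb R)$, because $\beta_1^{(2)}(\Gamma)=0$. Its nonuniform lattices then contain $\mathbb Z^2$, so its hyperbolic lattices are uniform.

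In both cases $\iota(\Gamma)$ and $\rho(\Lambda)$ are uniform lattices in $G$, and therefore $\Gamma$ and $\Lambda$ are quasi-isometric. $\square$
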